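# Colouring Latin squares: a proof of the Cavenagh–Kuhl conjecture for large even orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** The chromatic number of a Latin square is the least number of partial transversals into which its cells can be partitioned. Cavenagh and Kuhl conjectured that a Latin square of order $n$ has chromatic number at most $n+2$, and at most $n+1$ when $n$ is odd. We prove the bound $n+2$ for all sufficiently large $n$. This is best possible for every even $n$, and it contains Montgomery's theorem that every large Latin square has a partial transversal of size $n-1$.

## 1 Introduction

A **partial transversal** of a Latin square of order $n$ is a set of cells no two of which share a row, a column or a symbol. It is a **transversal** if it has $n$ cells. Transversals of the multiplication table of a group correspond to orthomorphisms, and the absorption method has made these well understood. Müyesser and Pokrovskiy [17] found them inside random-like subsets of groups. Müyesser [16] prescribed their cycle type, proving the Friedlander–Gordon–Tannenbaum conjecture for large groups, and asked how much of this survives in an arbitrary Latin square.

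In that setting the central problem is the Ryser–Brualdi–Stein conjecture: there is always a partial transversal of size $n-1$, and a transversal if $n$ is odd. Keevash, Pokrovskiy, Sudakov and Yepremyan [11] found partial transversals of size $n-O(\log n/\log\log n)$, and Montgomery [15] reached $n-1$ for large $n$.

Orthomorphisms matter in design theory because the translates of one transversal partition the whole table. A general Latin square $L$ has no translations, so a partition is much harder to find than a single transversal. The **chromatic number** $\chi(L)$ is the least number of partial transversals that partition the cells of $L$. Thus $\chi(L)=n$ exactly when $L$ has an orthogonal mate. If $L$ has no transversal, as for the cyclic group of any even order, then $\chi(L)\ge\lceil n^2/(n-1)\rceil=n+2$. Cavenagh and Kuhl [4] conjectured that nothing worse can happen, as did Besharati, Goddyn, Mahmoodian and Mortezaeefar [2].

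**Conjecture 1.1 (Cavenagh–Kuhl).** *A Latin square of order $n$ has chromatic number at most $n+2$ if $n$ is even, and at most $n+1$ if $n$ is odd.*

Considering a largest colour class shows that this implies the Ryser–Brualdi–Stein conjecture. It is known for abelian groups [8], and Bowtell and Montgomery [3] proved that almost every Latin square has $\chi(L)=n$. For arbitrary squares, the theorem of Pippenger and Spencer [18] gives $\chi(L)\le n+o(n)$, and that of Molloy and Reed [13] gives $\chi(L)\le n+n^{2/3+o(1)}$. To our knowledge, every earlier general bound exceeds $n$ by a power of $n$. We prove the sharp bound.

**Theorem 1.2.** *There is a constant $c>0$ such that every Latin square of sufficiently large order $n$ can be partitioned into at most $n+2$ partial transversals, at least $n-n^{1-c}$ of which have size $n-1$. In particular, Conjecture 1.1 holds for all sufficiently large even $n$.*

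**Remark 1.3.** For odd $n$ we miss the conjectured bound by one. The bound $n+1$ would imply Ryser's conjecture, which we do not prove.

**Remark 1.4.** We do not use Montgomery's theorem, so we obtain a new proof of it. Unlike [15], we never identify any algebraic structure in the square.

## 2 Main theorem and overview of the proof

### 2.1 Definitions

Fix a Latin square of large order $n$. Its rows, columns and symbols form the three **parts** of a vertex set $V$. A **triple** consists of one vertex from each part. The $n^2$ **entries** of the square form a set $E$ of triples, and any two vertices in different parts lie in exactly one entry. Partial transversals are matchings in $E$. For $F\subseteq E$, we write $d_F(v)$ for the degree of $v$ and $\Delta(F)$ for the maximum degree. A set of vertices, or a real vector indexed by vertices, is **balanced** if it has the same size, or sum, on each part.

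A **position** is a pair $(v,\alpha)$ of a vertex and a colour. Giving a triple $e$ the colour $\alpha$ **uses** the positions $(v,\alpha)$ with $v\in e$. A colouring is **proper** if it uses no position twice. For a set $P$ of positions, put $P(v)=\{\alpha:(v,\alpha)\in P\}$ and $P_\alpha=\{v:(v,\alpha)\in P\}$.

Let $W\subseteq V$ have $m$ vertices in each part. A set $F$ of entries inside $W$ is **$(q,\delta)$-typical on $W$** if:

- every vertex of $W$ has degree $(1\pm n^{-\delta})q$;
- for any two parts, the $m\times m$ zero-one matrix $M$ recording which pairs lie in an entry of $F$ satisfies $\|M-(q/m)J\|\le n^{-\delta}q$.

Here $J$ is the all-ones matrix and $\|\cdot\|$ is the operator norm.

Throughout, $\xi=10^{-5}$ and $\kappa=10^{-7}$. Implicit constants may depend on fixed parameters such as $\delta$ and $\varepsilon$. An event holds **with very high probability** if its failure probability is smaller than every fixed power of $1/n$.

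### 2.2 The main theorem modulo key lemmas

The first lemma fills a prescribed set $P$ of positions exactly, with help from a reserve $(F_0,P')$.

**Lemma 2.1 (Nibble).** *Fix $\delta>0$. Let $K$ be a set of $q$ colours with $n^\delta\le q\le n$. Let $F$ be $(q,\delta)$-typical on a set $W$ with $m$ vertices in each part. Let $F_0$ be a set of entries inside $W$, disjoint from $F$, with $\Delta(F_0)\le q$. Let $P,P'\subseteq W\times K$ be disjoint, and let $0\le\sigma\le n^{-\delta}$. Suppose that for all $v\in W$ and $\alpha\in K$:*

- **(N1)** *$|P(v)|=(1-\sigma)d_F(v)\pm(\sigma/\log n+q^{-2\xi})q$;*
- **(N2)** *at most $n^{-\delta}q$ entries of $F$ through $v$ have another vertex outside $P_\alpha$;*
- **(N3)** *the three parts of $P_\alpha$ differ in size by at most $q^{-2\xi}m$;*
- **(N4)** *at least $q^{1-\xi}$ entries of $F_0$ through $v$ have their other two vertices in $P'_\alpha$.*

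*Then some subset of $F\cup F_0$ has a proper colouring that uses every position of $P$ and otherwise uses only positions of $P'$, at most $q^{-\xi}m$ in each colour.*

The second lemma sets aside a structure that completes each colour class almost perfectly.

**Lemma 2.2 (Finishing).** *Fix a sufficiently small $\varepsilon>0$. Let $K$ be a set of $q$ colours, where either* (a) *$n^{10^{-9}}\le q\le n^{1-4\varepsilon}$ or* (b) *$n/2\le q\le n$. Put $\tau=q^{-2\kappa}$. Let $E'\subseteq E$ have $\Delta(E')\le n^{1-2\varepsilon}$, and let $V_0$ and $X_\alpha$ $(\alpha\in K)$ be sets of at most $n^{1-2\varepsilon}$ vertices.*

*Then there are sets $F_0\subseteq A\subseteq E\setminus E'$ and balanced sets $U_\alpha\subseteq W_\alpha\subseteq V\setminus X_\alpha$ with the following properties.*

- **(F1)** *$\Delta(A)\le\tau q$, each $|W_\alpha|\le\tau n$, and each vertex lies in at most $\tau q$ of the sets $W_\alpha$.*
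- **(F2)** *For all $v\in V$ and $\alpha\in K$, at least $q^{1-\xi}$ entries of $F_0$ through $v$ have their other two vertices in $U_\alpha$.*
- **(F3)** *For any balanced sets $U'_\alpha\subseteq U_\alpha$ of size at most $q^{-\xi}n$, there are sets $H_\alpha\subseteq W_\alpha\setminus(U'_\alpha\cup V_0)$ and pairwise disjoint matchings $M_\alpha\subseteq A\setminus F_0$ such that $M_\alpha$ has vertex set $W_\alpha\setminus(U'_\alpha\cup H_\alpha)$. Moreover:*
  - *in case* (a)*, the sets $H_\alpha$ are pairwise disjoint and lie in a balanced set $V'\subseteq V\setminus V_0$ of size at most $3qn^\varepsilon$ that does not depend on the sets $U'_\alpha$;*
  - *in case* (b)*, each $H_\alpha$ is a single triple, and no vertex lies in three of them.*

The third lemma absorbs the last uncoloured entries while wasting at most two positions at each vertex.

**Lemma 2.3 (Absorption).** *There is $\delta_0>0$ such that the following holds. Let $G\subseteq E'\subseteq E$ with $\Delta(E')\le n^{1-\kappa/4}$, and let $V_0$ be a set of at most $n^{1-\kappa/4}$ vertices. Let $j\ge n^{10^{-9}}$ be an integer with $2j\le d_G(v)\le n^{10^{-8}}$ for all $v$. Let $K$ be a set of $\lceil n^{1/10}\rceil$ colours. Then there are $E^*\subseteq E\setminus E'$, $P^*\subseteq V\times K$ and $\omega\colon V\to\{0,1,2\}$ with the following properties.*

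- **(A1)** *Each $P^*_\alpha$ is balanced and has size at most $n^{1-\delta_0}$. The support of $\omega$ avoids $V_0$ and has size at most $n^{1-\delta_0}$.*
- **(A2)** *$|P^*(v)|=d_{E^*}(v)+j+\omega(v)$ for all $v$.*
- **(A3)** *If $R\subseteq G$ satisfies $\Delta(R)\le j$ and $\sum_v(j-d_R(v))\le n^{1/2}$, then $R\cup E^*$ has a proper colouring using only positions of $P^*$.*

**Proof of Theorem 1.2.** Fix $\varepsilon$ small in terms of $\delta_0$ and $\kappa$. For $2\le i\le\ell$ let $q_i=\lceil n^{(1-\kappa/2)^{i-1}}\rceil$, where $\ell=O(1)$ is the first index with $q_\ell\le n^{10^{-8}}/2$. Let $q_1=n+2-\sum_{i\ge2}q_i$. Split $n+2$ colours into sets $K_1,\dots,K_\ell$ of sizes $q_1,\dots,q_\ell$. Put
$$d_i=\lceil q_i^{1-\kappa}\rceil,\qquad \tau_i=q_i^{-2\kappa},\qquad \phi_i=q_i^{-\kappa/8},\qquad j=d_\ell .$$

*Preparation.* Apply Lemma 2.2(a) to $K_2,\dots,K_\ell$ in turn, with $X_\alpha=\emptyset$. This gives pairwise disjoint sets $A_i$ of entries, pairwise disjoint sets $V'_i$ of vertices, and sets $U_\alpha\subseteq W_\alpha$. Let $V_0=\bigcup_{i\ge2}V_i'$.

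For $i\ge2$, let $S_i$ be a $\phi_i$-random subset of $V\times K_i$. By (F1) and Chernoff's bound, we can fix $S_i$ so that each $|(S_i)_\alpha|\le4\phi_in$, and so that every triple lies in $(S_i)_\alpha\setminus W_\alpha$ for at least $\phi_i^3q_i/2$ colours $\alpha\in K_i$.

Next put each entry outside $\bigcup_{i\ge2}A_i$ into at most one of $F_2,\dots,F_\ell$, independently, choosing $F_i$ with probability $(q_i+d_i-d_{i-1})/n$. Let $G_i=F_i\cup A_i$. By Chernoff's bound and Lemma 3.2, we can fix an outcome such that, for some constant $\delta>0$ and all $i\geq 2$:

- $F_i$ is $(q_i,\delta)$-typical on $V$;
- for all $v\in V$ and $\alpha\in K_i$, at most $n^{-\delta}q_i$ entries of $F_i$ through $v$ have another vertex in $W_\alpha\cup(S_i)_\alpha$;
- $d_{G_i}(v)=q_i+d_i-d_{i-1}\pm O(\tau_iq_i)$ for all $v$.

Apply Lemma 2.3 with $G=G_\ell$, $E'=\bigcup_{i\ge2}G_i$ and some $K\subseteq K_1$, obtaining $E^*,P^*,\omega$. Then apply Lemma 2.2(b) to $K_1$, avoiding the entries $E'\cup E^*$, the vertices $V_0\cup\operatorname{supp}\omega$, and the sets $X_\alpha=P^*_\alpha$. This gives $A_1$ and sets $U_\alpha\subseteq W_\alpha$ for $\alpha\in K_1$.

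Put $G_1=E\setminus(E'\cup E^*)$ and $F_1=G_1\setminus A_1$. The set $E\setminus F_1$ has maximum degree $O(q_2)$. So, after decreasing $\delta$, the set $F_1$ is $(q_1,\delta)$-typical, and for $\alpha\in K_1$ at most $n^{-\delta}q_1$ entries through any vertex have another vertex in $W_\alpha\cup P^*_\alpha$.

*A counting identity.* We colour in $\ell$ rounds. After round $i$, all of $G_1\cup\dots\cup G_i$ except a remainder $R_i\subseteq G_i$ will be properly coloured from $K_1\cup\dots\cup K_i$, without using $P^*$. A **hole** is an unused position in these colours that is not in $P^*$. Let $\mathrm{hole}_i(v)$ count the holes at $v$, and put
$$D_i(v)=j+\sum_{k>i}\big(q_k-d_{G_k}(v)\big)=d_i\pm O(\tau_iq_i).$$
The number of coloured entries at $v$ equals the number of used positions at $v$. With (A2), this gives
$$d_{R_i}(v)=D_i(v)+\omega(v)+\mathrm{hole}_i(v)-2. \tag{1}$$
We maintain that $\omega+\mathrm{hole}_i\le2$, that $\mathrm{hole}_i$ is balanced, and that it vanishes on $V'_k$ for $k>i$.

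*Round $i$.* If $i\ge2$, we first colour $R_{i-1}$ greedily, giving each entry a colour $\alpha\in K_i$ for which it lies in $(S_i)_\alpha\setminus W_\alpha$. This is possible because (1) gives $\Delta(R_{i-1})=O(d_{i-1})=o(\phi_i^3q_i)$.

In round $\ell$ we colour some dummy triples in the same way. They are chosen so that each vertex $v$ lies in exactly
$$2-\omega(v)-\mathrm{hole}_{\ell-1}(v)-1_{V'_\ell}(v)$$
of them. These numbers are nonnegative, and they are balanced because $\omega$ is balanced by (A1) and (A2). So such a multiset of triples exists. The positions taken by dummy triples will remain holes.

Let $P$ consist of the positions $(v,\alpha)\in V\times K_i$ that have not been taken, are not in $P^*$, and have $v\notin W_\alpha$. Every $P_\alpha$ is balanced. By (F1), together with (1) if $i\ge2$ and (A2) if $i=1$,
$$|P(v)|=d_{G_i}(v)-D_i(v)\pm O(\tau_iq_i)=d_{F_i}(v)-d_i\pm O(\tau_iq_i).$$
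Hence Lemma 2.1 applies with $F=F_i$, $\sigma=q_i^{-\kappa}$, $P'_\alpha=U_\alpha$, and the set $F_0\subseteq A_i$ from (F2). Its colouring uses all of $P$ and, in each colour $\alpha$, a balanced set $U'_\alpha\subseteq U_\alpha$ of size at most $q_i^{-\xi}n$. Add the matching $M_\alpha$ from (F3) to colour $\alpha$. The new holes come from the sets $H_\alpha$ and the dummy triples, so the invariants are preserved.

*Conclusion.* After round $\ell$ we have $\omega+\mathrm{hole}_\ell=2$ outside $V'_\ell$, and $\omega+\mathrm{hole}_\ell\in\{1,2\}$ on $V'_\ell$. By (1), $R_\ell$ satisfies the hypothesis of (A3), which completes the colouring. Every colour in $K_1\setminus K$ has exactly one triple of holes, so its class has size $n-1$. ∎

### 2.3 Overview of the key lemmas

The overall plan of a reserve, a nibble and an absorber follows [16] and the proofs of the existence of designs [5, 7, 10]. Lemma 2.1 is a form of the regularity boosting of Glock, Kühn, Lo and Osthus [7], and the rounds above are modelled on their iterative absorption.

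The main work is in Lemma 2.2. The absorber of [16] handles zero-sum sets, and its gadgets come from solving equations in a group. In a general square we do not know what "zero-sum" should mean. Montgomery [15] deals with this by finding an approximate algebraic structure and combining it with an "addition structure" that sums up the leftover vertices. We keep the idea of summing up the leftover, but carry it out in three different steps.

1. Every triple defines a random walk step on the rows, and $O(\log n)$ random triples define an expander, as in the Alon–Roichman theorem [1]. This lets us repeatedly replace $2m_0$ possible leftover triples by $m_0$ others, where $m_0=O(\log n)$. The result is an absorber that leaves only $O(1)$ holes.
2. This absorber has only polynomially many possible sets of holes. A pigeonhole argument turns it into a gadget from which almost any entry can be deleted without destroying its perfect matching.
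3. Five such deletions merge two triples of holes into one. The last merger is flexible enough to spread the final holes evenly over $V$.

Lemma 2.3 uses Montgomery's robustly matchable bipartite graphs [14] twice. The first use moves all uncertainty into a small set of vertices, where a nibble greatly reduces it. The second moves what remains onto private vertices.

### 2.4 Organisation

Section 3 collects standard tools. Lemmas 2.1, 2.2 and 2.3 are proved in Sections 4, 5 and 6 respectively. Section 7 discusses open problems.

## 3 Preliminaries

### 3.1 Concentration inequalities

We use Chernoff's bound freely, including its upper tail for sums of indicators whose conditional probabilities given the past are bounded.

**Lemma 3.1 (Azuma; see [12]).** *Let $X$ be a function of independent random variables and of independent uniformly random permutations of total length $N$. Suppose that changing the $i$th variable changes $X$ by at most $c_i$, and that a transposition changes $X$ by at most $c$. Then*
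$$\mathbb P(|X-\mathbb EX|\ge t)\le2\exp\Big(-\frac{t^2}{2(\sum_ic_i^2+Nc^2)}\Big).$$

**Lemma 3.2 (Matrix Bernstein [19]).** *Let $X_i$ be independent $d\times d$ random matrices with mean zero and norm at most $1$. Suppose $\sum\mathbb EX_iX_i^{\mathsf T}$ and $\sum\mathbb EX_i^{\mathsf T}X_i$ have norm at most $s$. Then*
$$\mathbb P\big(\|\textstyle\sum X_i\|\ge t\big)\le2d\exp\big(-t^2/(2s+t)\big).$$

In particular, suppose entries are sampled independently with expected degrees $O(q)$, where $q\ge n^\delta$. Then with very high probability the three matrices in the definition of typicality are within $q^{0.6}$ of their expectations in norm. We also use that a matrix whose absolute row and column sums are at most $s$ has norm at most $s$.

### 3.2 Matchings

**Theorem 3.3 (Ehard, Glock and Joos [6]).** *Let $r\ge2$ and $\gamma=1/(100r^2)$, and let $\Delta$ be large. Let $\mathcal H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\gamma^2})$ edges. Given at most $\exp(\Delta^{\gamma^2})$ nonnegative functions $f$ on the edges, each with $f(\mathcal H)\ge\Delta^{3/2}\max f$, there is a matching $M$ with $f(M)=(1\pm\Delta^{-\gamma})f(\mathcal H)/\Delta$ for all of them.*

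**Corollary 3.4.** *Let $2\le r\le10$ and $n^\delta\le D\le n$. Consider an $r$-uniform hypergraph on $n^{O(1)}$ vertices with nonnegative edge weights, where the total weight is at most $1$ at each vertex and at most $1/D$ at each pair. Take $n^{O(1)}$ vertex sets $S$, all of whose elements have weight at least $1-\eta\ge1/2$. Then some matching leaves at most $(\eta+2D^{-10\xi})|S|+D^{2/3}$ vertices of each $S$ uncovered.*

*Proof.* Keep each edge independently with probability $D$ times its weight. With very high probability, every degree is within $D^{2/3}$ of its mean and all codegrees are at most $D^{1/2}$. Apply Theorem 3.3 with $\Delta=D+D^{2/3}$ and the functions $e\mapsto|e\cap S|$ for those $S$ with $|S|\ge D^{2/3}$. ∎

**Theorem 3.5 (Haxell [9]).** *If the vertices of a graph of maximum degree $\Delta\geq 1$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.*

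### 3.3 Templates

**Lemma 3.6.** *Let $h$ be sufficiently large, $h\le z\le2h$ and $y\ge300h$. There is a bipartite graph with classes $X$ and $Y\cup Z$, where $|Y|=y$, $|Z|=z$ and $|X|=y+h$, such that:*

- *vertices of $X$ have degree at most $3$, and all others have degree at most $100$;*
- *for every $Z'\subseteq Z$ of size $h$, there is a perfect matching between $X$ and $Y\cup Z'$.*

We call such a graph a **template** with parameter $h$.

*Proof.* Montgomery [14] constructs a graph with the matching property, with $|X|=3h$, $|Y|=|Z|=2h$ and maximum degree at most $100$. Delete vertices of $Z$ until $|Z|=z$.

We lower the degrees by a device from [16]. Replace each $x\in X$, with neighbours $a_1,\dots,a_d$, by vertices $x_1,\dots,x_d$, and add vertices $y_1,\dots,y_{d-1}$ to $Y$. Join $x_i$ to $a_i$, and to $y_{i-1}$ and $y_i$ where these exist. If $x$ was matched to $a_i$, match $x_i$ to $a_i$, match $x_k$ to $y_k$ for $k<i$, and match $x_k$ to $y_{k-1}$ for $k>i$. Now $|Y|\le299h$. Add isolated edges between $X$ and $Y$ until $|Y|=y$. ∎

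## 4 Nibble with prescribed positions

For $y\in\mathbb R^F$, write $\partial y(v)=\sum_{e\ni v}y(e)$. This vector is always balanced.

**Lemma 4.1.** *Let $F$ be $(q,\delta)$-typical on $W$. There is a linear map $\Phi$ from the balanced vectors in $\mathbb R^W$ to $\mathbb R^F$ with $\partial\Phi x=x$ and $\|\Phi x\|_\infty=O(\|x\|_\infty/q)$.*

*Proof.* Let $\bar x$ be the mean of $x$, and put $\Phi_0x(e)=\big(\sum_{v\in e}x(v)-2\bar x\big)/q$. The operator $\Psi=I-\partial\Phi_0$ preserves balanced vectors, and $\|\Psi x\|_\infty\le7\|x\|_\infty$. Also
$$-\Psi x(v)=\Big(\frac{d_F(v)}q-1\Big)\big(x(v)-2\bar x\big)+\Big(\frac1q\sum_{u}x(u)-2\bar x\Big),$$
where $u$ runs over the other vertices of the entries of $F$ through $v$. By typicality, $\|\Psi x\|_2\le5n^{-\delta}\|x\|_2$. Therefore
$$\|\Psi^kx\|_\infty\le\min\{7^k,\ \sqrt{3n}\,(5n^{-\delta})^k\}\,\|x\|_\infty .$$
These factors have a sum bounded in terms of $\delta$. Take $\Phi=\Phi_0\sum_{k\ge0}\Psi^k$. ∎

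**Lemma 4.2.** *In the setting of Lemma 2.1, let $\Omega=\{(e,\alpha)\in F\times K:e\subseteq P_\alpha\}$. There are weights $w\colon\Omega\to[0,2/q]$ such that each entry has total weight at most $1$, and each position of $P$ has total weight between $1-O(q^{-2\xi})$ and $1$.*

*Proof.* Put $\phi=n^{-\xi\delta}$. By (N1), each $e\in F$ has $(e,\alpha)\in\Omega$ for all but $O(\phi q)$ colours. By (N2), for each $(v,\alpha)\in P$, all but $O(\phi q)$ entries $e\in F$ through $v$ have $(e,\alpha)\in\Omega$.

The *image* of a real function $w$ on $F\times K$ is the pair $(y,x)$ given by $y(e)=\sum_\alpha w(e,\alpha)$ and $x_\alpha=\partial w(\cdot,\alpha)$. Call a pair $(y,x)$ *consistent* if each $x_\alpha$ is balanced and supported on $P_\alpha$, and $\partial y=\sum_\alpha x_\alpha$. Functions supported on $\Omega$ have consistent images.

Let $(y,x)$ be consistent, with maximum norm $s$. It is the image of
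$$w(e,\alpha)=\frac{y(e)}q+\Phi\Big(x_\alpha-\frac1q\sum_\beta x_\beta\Big)(e),$$
whose values are $O(s/q)$. Restricting $w$ to $\Omega$ changes its image by a consistent pair of norm $O(\phi s)\le s/2$. Iterating, we find that $(y,x)$ is the image of a function supported on $\Omega$ with values $O(s/q)$.

Double counting with (N2) shows that each part of $P_\alpha$ has size at least $m/2$. By (N3), we can choose a balanced vector $x_\alpha$ that is zero outside $P_\alpha$ and lies in $[1-2q^{-2\xi},1]$ on $P_\alpha$. Put
$$y=1-\sigma+\Phi\Big(\sum_\alpha x_\alpha-(1-\sigma)d_F\Big).$$
Then $(y,x)$ is consistent. By (N1) we have $y=1-\sigma\pm O(\sigma/\log n+q^{-2\xi})$, so $y\le1+O(q^{-2\xi})$.

The constant function $1/q$ on $\Omega$ has an image within $O(\phi)$ of $(y,x)$. Correcting it as above gives weights $(1\pm O(\phi))/q$ with image exactly $(y,x)$. Scale these by a suitable factor $1-O(q^{-2\xi})$. ∎

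**Proof of Lemma 2.1.** Regard $(e,\alpha)\in\Omega$ as a hyperedge consisting of $e$ and the three positions it uses. Two such hyperedges share at most one element. Apply Corollary 3.4 with the weights of Lemma 4.2, with $D=q/2$, and with the following subsets of $P$:

- the positions at a given vertex;
- the positions of a given colour;
- for given $u$ and $\alpha$, the positions $(v,\alpha)$ such that $v\neq u$ shares an entry of $F_0$ with $u$.

We obtain a proper colouring of part of $F$ using only positions of $P$. It leaves $O(q^{1-2\xi})$ unused positions in each set of the first and third kinds, and $O(q^{-2\xi}m)$ in each set of the second kind.

An *option* for an unused position $(v,\alpha)\in P$ is a pair $(e,\alpha)$, where $e$ is one of the entries given by (N4). Two options conflict if they have the same entry or use a common position of $P'$. By the bounds for the first and third kinds of set, each option conflicts with $O(q^{1-2\xi})$ options for other positions. Each unused position has at least $q^{1-\xi}$ options, so Theorem 3.5 selects non-conflicting options for all of them. These use $O(q^{-2\xi}m)\le q^{-\xi}m$ positions of $P'$ in each colour. ∎

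## 5 Finishing the colour classes

### 5.1 Chains

Let $t=(r,c,s)$ be a triple, $z$ a row and $a$ a column. The **link** from $z$ through $t$ with **seed** $a$ consists of five entries:
$$\text{negative: }(z,a,b),\ (z',a',b');\qquad\text{positive: }(r,a,b'),\ (z',c,b),\ (z'',a',s).$$
These conditions determine $b,b',z',a',z''$ in turn. The link **ends** at $z''$.

A **chain** through $t_1,\dots,t_k$ is a sequence of links through these triples, each starting where the previous one ends. It is **closed** if it ends at its first row. Its **inner vertices** are the vertices of its negative entries. In a **random chain**, the first row and the seeds are independent and uniform.

**Observation 5.1.**

1. *Fix $t$, and let $z$ and $a$ be independent and uniform. Then each inner vertex of the link is uniform on its part, and each of its five entries lies in a given set $E'$ with probability at most $\Delta(E')/n$.*
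2. *The transition matrix $M_t$ of the step $z\mapsto z''$ with a uniform seed is doubly stochastic, and its average over all triples $t$ is $J/n$.*
3. *In a random chain through independent uniform triples, the negative entries and the last row are independent and uniform.*

*Proof.* For fixed $t$ and $a$, the maps $z\mapsto b\mapsto z'\mapsto a'\mapsto z''$ are bijections. Also $a\mapsto b'$ is a bijection. So each inner vertex is uniform, and each entry is uniform among the entries through one of its vertices, conditionally on that vertex. This proves (1) and the first part of (2).

For fixed $z$ and $a$, the map $(r,c)\mapsto(z',b')$ is a bijection. When $r$ and $c$ are also fixed, so is $s\mapsto z''$. This proves the rest. ∎

Call a chain **clean** if its triples and negative entries are all pairwise disjoint. A clean closed chain has two states. When it is **off**, its negative entries cover exactly its inner vertices. When it is **on**, its positive entries cover exactly its inner vertices and its triples.

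A **capped chain** is a chain through $k\ge0$ triples, together with one more negative entry through its last row, called the cap. In a random capped chain the cap is uniform among such entries. A clean capped chain also has two states. The only difference is that, when it is on, three inner vertices stay uncovered: the first row, and the column and symbol of the cap. This triple is its **exit**.

### 5.2 An absorber that leaves boundedly many holes

Let $U$ have $2h$ vertices in each part. A **$T$-absorber** with **flexible set** $U$ consists of a balanced set $W\supseteq U$, a set $A$ of entries inside $W$, and a family of disjoint triples in $W\setminus U$ called exits. We require that for every balanced $U'\subseteq U$ with at most $h/2$ vertices in each part, some matching in $A$ has vertex set $W\setminus U'$ minus exactly $T$ exits.

**Lemma 5.2.** *For every $\varepsilon\in(0,1/20)$ there is $T\ge2$ such that the following holds for $n^{1/2}\le h\le n^{1-10\varepsilon}$ and a suitable $h'=O(h)$. Call a sequence of $h'$ disjoint triples a **frame**, and call the union of its first $2h$ triples its flexible set.*

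*Choose a frame uniformly at random among those avoiding a given set of at most $n^{1-\varepsilon}$ vertices. With probability $1-o(1)$ it is **good**, in the following sense. For every set $X_0$ of at most $n^{1-\varepsilon}$ vertices, and every $E'\subseteq E$ with $\Delta(E')\le n^{1-\varepsilon}$, there is a $T$-absorber $(W,A)$ with this flexible set such that:*

- *$W$ consists of the frame and vertices outside $X_0$, and $A\cap E'=\emptyset$;*
- *$|W|\le hn^\varepsilon$ and $\Delta(A)\le n^\varepsilon$;*
- *there are at most $n^\varepsilon$ exits, all disjoint from the frame.*

*Proof.* Let $b=\lfloor(\varepsilon/4)\log_2n\rfloor$ and $k=\lfloor b/100\rfloor$. Choose a constant $\lambda\le1/100$ with $\lambda^k\le n^{-2}$. Then choose a large even constant $T$, and put $m_0=Tb$.

*Step 1: reduction to a list of triples.* Take a template with parameter $h$, $|Z|=2h$ and $|Y|=300h$. Identify $Z$ with the first $2h$ triples of the frame and $Y$ with the next $300h$. This gives three copies of the template, one on each part. Let $U$ be the flexible set and $U_1$ the union of the triples in $Y$.

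Form a list $\mathcal T$ containing the $2h$ triples of $Z$ and, for each $x\in X$, the at most $27$ triples whose three vertices are neighbours of $x$. Thus $|\mathcal T|=O(h)$, and each vertex lies in $O(1)$ members of $\mathcal T$.

Suppose $U'\subseteq U$ has $u\le h/2$ vertices in each part. At least $2h-3u\ge h-u$ triples of $Z$ avoid $U'$. Remove $h-u$ of them from $U\setminus U'$, leaving $h$ vertices in each part. The three perfect matchings given by the template then show that $(U\setminus U')\cup U_1$ is a disjoint union of members of $\mathcal T$.

*Step 2: stages.* Cut $\mathcal T$ into groups $\mathcal T_1,\dots,\mathcal T_N$ of size at most $m_0$, with $N=\lceil|\mathcal T|/m_0\rceil$. Let the rest of the frame consist of sets $B_1,\dots,B_N$ of $m_0$ triples each, and put $B_0=\emptyset$. Split each $B_i$ into equal halves $B_i'$ and $B_i''$.

Stage $i$ has input $\mathcal T_i\cup B_{i-1}$, which we divide into at most $2T$ **blocks** of size at most $b$. We also divide $B_N$ into $T$ **final blocks** of size $b$. A **pattern** is a set of pairwise disjoint triples from one block, listed in a fixed order. All these choices refer only to places in the frame, so they are made before it is sampled.

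For a nonempty pattern at stage $i$, its **trial** is the following random chain. It passes through the pattern, then through $k$ independent uniform elements of $B_i'$, and then through $k$ independent uniform elements of $B_i''$.

*Step 3: good frames.* With probability $1-o(1)$, the frame has the following properties.

- (G1) For every half of every $B_i$, the average $\bar M$ of its matrices $M_t$ satisfies $\|\bar M-J/n\|\le\lambda$.
- (G2) Each trial has probability at most $n^{-1-\varepsilon}$ of being closed, having no repeated triple,* and having two negative entries that intersect.
- (G3) A random capped chain through any pattern in a final block, including the empty one, has pairwise disjoint negative entries with probability at least $1/2$.

(\*Here and below, a repeated triple means that some element of $B_i$ is chosen twice.)

To see this, note that any event depending on $O(\log n)$ vertices of the frame is at most twice as likely as it would be for independent uniform vertices. By Observation 5.1(2) and Lemma 3.2, each half violates (G1) with probability at most $n^{-2}$, provided $T$ is large. By Observation 5.1(3), the probability in (G2) has expectation $O(\log^2n/n^2)$. There are $O(h2^b)$ patterns, so Markov's inequality bounds the failure probability of (G2) by $O(h2^bn^{-1+\varepsilon}\log^2n)=o(1)$. Property (G3) follows in the same way.

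Fix a frame with these three properties. We show that it is good.

**Claim.** *Let $B^-\subseteq B_i$ have size at most $4kT$. A trial at stage $i$ is closed, has no repeated triple, and avoids $B^-$ with probability at least $0.7\cdot0.9^{2k}/n$.*

*Proof of Claim.* Condition on the first row $z_0$ and on the row $z_1$ reached after the pattern. Call a sequence of steps *allowed* if it avoids $B^-$ and has no repeated triple. Let $\mu_l(z)$ be the probability that the first $l$ steps from $B_i'$ are allowed and lead from $z_1$ to $z$.

At each step, at most $4kT+k\le m_0/20$ triples are ruled out, which is at most a tenth of $B_i'$. Hence $\|\mu_{l+1}\|_1\ge0.9\|\mu_l\|_1$. Also $\mu_{l+1}\le\mu_l\bar M$ pointwise. By (G1), the quantities $\theta_l=n\|\mu_l\|_2^2/\|\mu_l\|_1^2$ satisfy
$$\theta_0=n,\qquad\theta_{l+1}\le(1+\lambda^2\theta_l)/0.81\le1.235+\lambda\theta_l.$$
So $\theta_k\le1.3$. That is, $\mu_k/\|\mu_k\|_1$ is within $\sqrt{0.3/n}$ of the uniform vector in Euclidean norm.

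The same argument applies to the steps from $B_i''$, run backwards from $z_0$ with the transposed matrices. The two normalised vectors therefore have inner product at least $0.7/n$. Each had mass at least $0.9^k$ before normalising, which proves the claim. ∎

*Step 4: choosing the chains.* We choose clean chains one at a time. Call a vertex *forbidden* if it lies in $X_0$, in the frame, or among the inner vertices of an earlier chain. There will always be $O(n^{1-\varepsilon})$ forbidden vertices. A chain is *valid* if it is clean, has no forbidden inner vertex, and has no entry in $E'$.

By (G1), all entries of $\bar M^k$ are at most $2/n$. So a trial is closed with probability at most $2/n$. Now fix one of its links. The remaining links, in cyclic order, include $k$ consecutive steps from one half of $B_i$, so their transition matrix also has entries at most $2/n$. By Observation 5.1(1), the probability that the trial is closed and this link contains a forbidden inner vertex or an entry of $E'$ is $O(n^{-1-\varepsilon})$.

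Combine this with (G2) and the Claim, noting that $0.9^{2k}\ge n^{-\varepsilon/1000}$. For each $B^-$ as in the Claim, a trial conditioned on being closed is valid and avoids $B^-$ with probability at least $n^{-\varepsilon/100}$. By averaging, for any collection of such sets $B^-$, some valid closed chain avoids a proportion $n^{-\varepsilon/100}$ of them.

There are at most $2^{m_0}$ sets $B^-$. So for each nonempty pattern at each stage we can greedily choose $O(n^{\varepsilon/100}\log n)$ valid closed chains through it, such that every $B^-$ is avoided by one of them. For each pattern in a final block, including the empty pattern, choose one valid capped chain, using (G3) and Observation 5.1(1).

Let $W$ consist of the frame and all inner vertices, and let $A$ consist of all entries of the chosen chains. The exits are those of the capped chains. There are $O(hn^{\varepsilon/2})$ chains, each of length $O(\log n)$, and each vertex lies in $O(n^{\varepsilon/2})$ of them. The stated bounds follow.

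*Step 5: absorbing.* Given $U'$, write $(U\setminus U')\cup U_1$ as a disjoint union of members of $\mathcal T$. Call these members, and all triples of $B_1,\dots,B_N$, *pending*. Start with every chain off.

At stage $i$, go through the blocks in turn. If the pending triples of a block form a nonempty pattern, switch on a chain for this pattern that avoids the triples of $B_i$ covered so far. There are at most $2k\cdot2T$ such triples, so this chain exists. The triples it covers stop being pending.

At the end, only triples of $B_N$ are pending. For each of the $T$ final blocks, switch on the capped chain for its pending pattern. The resulting matching covers all of $W$ except $U'$ and $T$ exits. ∎

### 5.3 Deleting an entry

**Lemma 5.3.** *Let $(W,A)$ be an absorber from Lemma 5.2, with flexible set $U$, and let $\mathcal E$ be a set of entries inside $U$. There is a balanced set $Y$ with $U\subseteq Y\subseteq W$, and a matching $N\subseteq\mathcal E$ of size at most $n^{0.1}$, such that $A\cup N$ contains:*

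- *a perfect matching of $Y$;*
- *a perfect matching of $Y\setminus e$, for all but at most $n^{1.95}$ entries $e\in\mathcal E$.*

We call $Y$ a **gadget**, and call these entries $e$ **removable**.

*Proof.* For each admissible $U'$, fix a matching as in the definition of an absorber, and let $H(U')$ be the union of the exits it misses. There are at most $n^T$ possible values of $H(U')$. If $|\mathcal E|\le n^{1.95}$, take $Y=W\setminus H(\emptyset)$ and $N=\emptyset$.

Otherwise let $s=\lfloor n^{0.1}\rfloor$, and choose $e_1,\dots,e_s\in\mathcal E$ independently and uniformly. They are pairwise disjoint with probability at least $1-n^{-0.7}$. In that case write $H(I)=H(\bigcup_{i\in I}e_i)$ for $I\subseteq[s]$. Then $W\setminus H(I)$ has a perfect matching consisting of the entries $e_i$ with $i\in I$ and entries of $A$.

Let $I^*$ be an independent uniformly random subset of $[s]$. Call an index *missing* if it lies in no set $I$ with $H(I)=H(I^*)$. A fibre of $H$ that avoids $l$ indices has at most $2^{s-l}$ members. So at least $l$ indices are missing with probability at most $n^T2^{-l}$, and the expected number of missing indices is $O(\log n)$.

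By symmetry, the event that the entries are not pairwise disjoint or that the index $s$ is missing has probability $O(\log n/s)$. Conditioning on $s\notin I^*$ at most doubles this. We can therefore fix disjoint $e_1,\dots,e_{s-1}$ and a set $I^*\subseteq[s-1]$ such that the event fails for all but $O(|\mathcal E|\log n/s)\le n^{1.95}$ choices of $e_s$.

Put $Y=W\setminus H(I^*)$ and $N=\{e_1,\dots,e_{s-1}\}$. For each of these choices of $e_s$, some $I\ni s$ has $H(I)=H(I^*)$. This gives a perfect matching of $Y$ containing $e_s$, with all its other entries in $A\cup N$. ∎

### 5.4 Mergers

For a triple $t=(r,c,s)$ and an entry $g=(x,y,z)$, take the three entries through $\{r,y\}$, $\{c,z\}$ and $\{s,x\}$. Their third vertices are a symbol, a row and a column, and so form a triple $t^g$.

Let $t$ and $t'$ be disjoint triples. Each ordered pair $(g,g')$ of entries defines a **merger** of $t$ and $t'$. Its six **positive** entries are those that define $t^g$ and $t'^{g'}$. Its five **negative** entries are $g$, $g'$, and the entries through:

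- the symbol of $t^g$ and the column of $t'^{g'}$;
- the row of $t^g$ and the symbol of $t'^{g'}$;
- the column of $t^g$ and the row of $t'^{g'}$.

The third vertices of these last three entries form a triple, the **output**. The **vertices of the merger** are the fifteen vertices of its negative entries. If they are distinct and avoid $t\cup t'$, then the positive entries form a matching that covers $t$, $t'$, and all of the fifteen except the output.

**Observation 5.4.** *In a uniformly random one of the $n^4$ mergers of $t$ and $t'$:*

- *each negative entry is uniform on $E$;*
- *each positive entry is uniform among the entries through its vertex of $t\cup t'$;*
- *any two of the fifteen vertices that lie in the same part are independent;*
- *each output vertex is independent of each of the other fourteen.*

*Proof.* The vertices of $g$ are uniform and pairwise independent. The symbol, row and column of $t^g$ are bijective functions of the column, symbol and row of $g$ respectively. The same holds for $g'$. Given $g$, the three output vertices are bijective functions of the three different vertices of $g'$, and symmetrically with $g$ and $g'$ exchanged. All four statements follow. ∎

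### 5.5 Proof of Lemma 2.2

Let $\rho=q^{-3\kappa}$ and $h=\rho n/2$, ignoring rounding. Take $\varepsilon$ so small that $n^{10\varepsilon}\le q^\kappa$, and take $T$ from Lemma 5.2.

*Random choices.* Each colour receives a **main** frame. In case (b) it also receives $T-1$ **groups** of five further frames. For each $\alpha$ independently, choose its frames disjointly and uniformly in $V\setminus X_\alpha$, conditioned on all of them being good. This conditioning increases probabilities by at most a factor $1+o(1)$ for each colour. Let $U_\alpha$ be the flexible set of the main frame.

Put each entry of $E\setminus E'$ into $F_0$ with probability $\rho q/n$. In case (b), put it into a disjoint set $F^\circ$ with probability $\rho$. In case (b) we also split $V$ into $V^1$ and $V^2$, putting each vertex into $V^1$ with probability $1/3$.

By Chernoff's bound and Lemma 3.1, the following hold with very high probability.

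- The sets $F_0$ and $F^\circ$ have maximum degree $O(\rho q)$, and each vertex lies in $O(\rho q)$ frames.
- For each $i$, each vertex lies in the flexible set of the $i$th frame of at most $(1+o(1))\rho q$ colours.
- The count in (F2) is always $(1+o(1))\rho^3q$, which exceeds $q^{1-\xi}$.

In case (b), fix a colour $\alpha$, one of its groups, and disjoint triples $t,t'$. Call a merger of $t$ and $t'$ **suitable** if:

- its vertices are distinct and avoid $V_0\cup t\cup t'$;
- its $i$th negative entry lies inside the flexible set of the $i$th frame of the group, for each $i\le5$;
- all eleven of its entries lie in $F^\circ$.

It has **type** $1$ or $2$ if all its vertices lie in $V^1$ or in $V^2$ respectively.

**Claim.** *With very high probability, for all such choices, there are $(1+o(1))(1/3)^{15}\rho^{26}n^4$ suitable mergers of type $1$ and $(1+o(1))(2/3)^{15}\rho^{26}n^4$ of type $2$. Each vertex lies in the output of at most $(1+o(1))(2/3)^{14}\rho^{25}n^3$ suitable mergers of type $2$.*

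*Proof of Claim.* By Observation 5.4, all but $o(n^4)$ mergers have distinct vertices outside $V_0\cup X_\alpha\cup t\cup t'$ and have no entry in $E'$. This gives the expectations of the first two counts. Each vertex or entry relevant to suitability affects $O(n^3)$ mergers, and these effects sum to $O(n^4)$. Lemma 3.1 gives concentration within $n^{3.6}$.

For the last count, fix an output vertex and drop the conditions on it. There are $n^3$ mergers with this output vertex, which gives the bound on the expectation. By Observation 5.4, each other vertex or entry affects $O(n^2)$ of them. Lemma 3.1 gives concentration within $n^{2.6}$. ∎

Fix an outcome with all these properties.

*Building the absorbers.* Apply Lemma 5.2 to the frames one at a time. Avoid the entries of $E'\cup F_0\cup F^\circ$ and of earlier absorbers. For a frame of colour $\alpha$, also avoid the following vertices:

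- those in $X_\alpha\cup V_0$, and those in the other frames and absorbers of colour $\alpha$;
- those already in at least $\rho qn^{3\varepsilon}$ absorbers;
- those already in an exit in case (a), or in at least $n^{1/2}$ exits in case (b).

These are at most $n^{1-\varepsilon}$ vertices. Each vertex ends up in $O(\rho qn^{3\varepsilon})$ absorbers. Let $A$ consist of $F_0$, $F^\circ$ and the entries of all absorbers. Then $\Delta(A)=O(\rho qn^{4\varepsilon})\le\tau q$, so the avoided entries always have small enough degree.

In case (a), let $W_\alpha$ be the vertex set of the absorber of colour $\alpha$, and let $V'$ be the union of all exits. Then (F1) and (F3) hold, and we are done. From now on assume case (b).

*Gadgets.* Turn the absorbers in the groups into gadgets, one at a time, by Lemma 5.3. Take $\mathcal E$ to be the set of entries of $F^\circ$ inside the flexible set, leaving out those in earlier matchings $N$ and those meeting a vertex covered by at least $n^{1/2}$ earlier matchings $N$. This leaves out $O(n^{1.6})$ entries. So in each gadget, all but $2n^{1.95}$ entries of $F^\circ$ inside the flexible set are removable. The union of the matchings $N$ has maximum degree $O(n^{1/2})$.

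Let $W_\alpha$ be the union of the main absorber and the gadgets of colour $\alpha$. Then (F1) holds.

*Merging.* Let the sets $U'_\alpha$ be given. For each $\alpha$, take the matching provided by the main absorber together with perfect matchings of the gadgets. This leaves $T$ uncovered triples in $W_\alpha\setminus U'_\alpha$.

Suppose we have a suitable merger of two uncovered triples, for a group not yet used. Call it **available** if its negative entries are removable, and its positive entries lie in no matching $N$ and have not been used in an earlier merger. Given an available merger, rematch each of the five gadgets so as to miss its negative entry, and add the six positive entries. This replaces the two uncovered triples by the output.

We first perform $T-2$ mergers of type $1$ for each colour, greedily. Each time we avoid the $O(n^{1/2})$ vertices that have already been vertices of $n^{1/2}$ mergers. Then every vertex lies in an uncovered triple $O(n^{1/2})$ times in total, and the used positive entries have maximum degree $O(n^{1/2})$. By Observation 5.4, at every step all but $O(n^{3.95})$ suitable mergers are available and avoid the excluded vertices. Since $\rho^{26}\ge n^{-78\kappa}$, the Claim shows that we never get stuck.

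Each colour now has two uncovered triples and one unused group. We choose the last mergers by a nibble. Form a $10$-uniform hypergraph whose vertices are the colours, two copies of each vertex of $V^2$, and the entries of $F^\circ$. Each available merger of type $2$ for colour $\alpha$ gives eight edges. Each such edge consists of $\alpha$, the six positive entries, and one copy of each output vertex. Spread a total weight of $1$ evenly over the edges containing each colour.

A vertex $v$ can be an output only for the at most $(1+o(1))\rho n$ colours whose relevant flexible set contains it. By the Claim, each of these colours contributes at most $(3/2+o(1))/(\rho n)$ to the two copies of $v$. So each copy has weight at most $3/4+o(1)$.

An entry can be positive only for the $O(n^{1/2})$ colours having an uncovered vertex on it, so its weight is $O(n^{-1/2}\rho^{-26})$. By Observation 5.4, every pair that contains no entry has weight $O(n^{-1}\rho^{-26})$. So Corollary 3.4 applies with $D=n^{1/3}$. It gives last mergers for all but $n^{1-\xi}$ colours, with distinct positive entries, and with each vertex in at most two outputs.

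For the remaining colours, choose available mergers of type $1$ greedily, with pairwise disjoint outputs. Their positive entries have two vertices in $V^1$, so they automatically differ from those chosen by the nibble. The used positive entries of type $1$ still have maximum degree $O(n^{1/2})$ if we avoid heavily used vertices as before. The disjointness condition excludes only $O(n^{4-\xi})=o(\rho^{26}n^4)$ further mergers, so the greedy choice succeeds.

Let $H_\alpha$ be the last output of colour $\alpha$. Then (F3) holds. ∎

## 6 Absorbing the last entries

**Proof of Lemma 2.3.** Put
$$Q=|K|,\qquad\beta=\xi/10,\qquad p=Q^{-1+\beta/2},\qquad\rho=Q^{-\beta},\qquad\phi=Q^{-\beta/10^4},\qquad D=n^{10^{-8}}.$$
Note that $D\le Q^{\beta/4}$.

*Step 1: random sets.* Take a $p$-random subset of $V$. Change at most $n^{1/2}$ vertices to obtain a set $U$ with $m=\lceil pn\rceil$ vertices in each part. An entry outside $E'$ is **inward at $v$** if it contains $v$ and its other two vertices lie in $U$.

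With very high probability, every vertex has $(1\pm n^{-\kappa/5})pm$ inward entries, and the entries outside $E'$ that lie inside $U$ form a $(pm,\kappa/6)$-typical set. For the norm condition between rows and columns, apply Lemma 3.2 to the permutation matrices of the sampled symbols. Their sum is within $O(n^{1/2})$ of $pJ$, and we pass to a submatrix and delete the entries of $E'$. The other pairs of parts are symmetric. Fix such a set $U$.

Choose disjoint random sets $S\subseteq V\times K$ and $P',P''\subseteq U\times K$, with densities $\phi$, $\rho$ and $1000\rho$. Put each entry outside $E'$ and inside $U$ into $F_0$ with probability $\rho^4Q/(pm)$. By Chernoff's bound, we can fix these sets so that:

- every set of at most $603$ vertices lies in $S_\alpha$ for at least $\phi^{603}Q/2$ colours, and each $|S_\alpha|\le4\phi n$;
- every triple inside $U$ lies in $P'_\alpha$ for at least $\rho^3Q/2$ colours;
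- each $|P'(u)|$ and $|P''(u)|$ is within $Q^{0.6}$ of its mean, and each part of $P'_\alpha$ and $P''_\alpha$ is within $n^{1/2}$ of its mean;
- $d_{F_0}(u)=(1+o(1))\rho^4Q$ for $u\in U$, and (N4) holds with $W=U$ and $q=Q$;
- for all $u\in U$ and $\alpha\in K$, only $O(\phi pm)$ entries inside $U$ through $u$ have another vertex in $(S\cup P'\cup P'')_\alpha$.

*Step 2: the first layer of templates.* For each $v\in V$, take a template $(X(v),Y(v),Z(v))$ with parameter $h(v)=d_G(v)-j$, with $|Z(v)|=d_G(v)$ and $|Y(v)|=300h(v)$. Call the elements of $Y(v)\cup Z(v)$ **slots** owned by $v$. Identify $Z(v)$ with the entries of $G$ through $v$.

We group the slots into **bundles** of three, with one owner in each part. Each $f\in G$ gives a bundle of three $Z$-slots. The $Y$-slots are bundled arbitrarily, which is possible because the vector $h$ is balanced.

We give each $x\in X(v)$ its own **special entry** $e_x\notin F_0$, inward at $v$. The **span** of a bundle consists of its three owners and, for each $x$ adjacent to one of its slots, the two vertices of $e_x$ other than the owner of that slot. We require these at most $603$ vertices to be distinct.

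Choose the special entries one at a time, each uniformly among the unused entries that respect this requirement. As long as no vertex lies in more than $Q$ special entries, there are at least $pm/2$ choices. Let $\mathrm{in}(u)$ count the special entries that contain $u$ but belong to another vertex. For at most $2m$ vertices $v$, the entry through $u$ and $v$ is inward at $v$, and each such $v$ has $O(D)$ special entries. By Chernoff's bound, with very high probability the process completes and
$$\mathrm{in}(u)=O(D/p)=O(Q^{1-\beta/4})\qquad\text{for all }u\in U.$$
Fix such an outcome. The vector $\mathrm{in}$ is balanced, since each part owns the same number of special entries.

Each span meets $O(Q^{1-\beta/4})=o(\phi^{603}Q)$ other spans. So we can greedily give each bundle a colour $\alpha$ with its span contained in $S_\alpha$, such that bundles with intersecting spans get different colours. While doing so we avoid the $O(DQ^{1/2})$ colours already given to at least $mQ^{-1/2}$ bundles with an owner in $U$. Each slot now determines an **owner position**, consisting of its owner and the colour of its bundle.

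Let $R$ be as in (A3). Colour each $f\in R$ with the colour of its bundle. This leaves at least $h(v)$ slots of $Z(v)$ free. Use the template to match $X(v)$ to $Y(v)$ and $h(v)$ of these free slots, and give each $e_x$ the colour of the slot matched to $x$. By the choice of spans, this is a proper colouring of $R$ and the special entries. It uses all but at most $n^{1/2}$ owner positions. It also uses exactly $\mathrm{in}(u)$ other positions at each $u\in U$, and no others.

Let $P=P(R)$ consist of the positions in $(U\times K)\setminus(P'\cup P'')$ that are neither owner positions nor used by this colouring. The number $b(u)=|P(u)|$ does not depend on $R$, and
$$b(u)=(1-1001\rho)Q-\mathrm{in}(u)\pm O(Q^{0.6}).$$
In each colour, the used positions are balanced and so are the owner positions. So the used positions that are not owner positions are balanced up to $n^{1/2}$. Each colour has $O(mQ^{-1/2})$ owner positions in $U$. Hence the parts of $P_\alpha$ differ in size by $O(mQ^{-1/2})$, and (N3) holds.

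*Step 3: a pool inside $U$.* Let $\Gamma$ be the set of entries inside $U$ that are not special and not in $E'\cup F_0$. It is $(pm,\kappa/7)$-typical. The vector $b'=(1-1001\rho)Q-\mathrm{in}$ is balanced. By Lemma 4.1, the weights
$$y=\frac Q{pm}+\Phi\Big(b'-\frac Q{pm}d_\Gamma\Big)$$
satisfy $\partial y=b'$ and $y=(1\pm n^{-\delta})Q/(pm)$, for some constant $\delta>0$.

Put each $e\in\Gamma$ into $F$ with probability $y(e)$. After decreasing $\delta$, we can fix an outcome in which $F$ is $(Q,\delta)$-typical on $U$ and $d_F(u)=b(u)\pm O(Q^{0.6})$. By the last property in Step 1, we can also ensure that (N2) holds for every set $P$ containing $(U\times K)\setminus(S\cup P'\cup P'')$. Every $P(R)$ is such a set, and $F$ does not depend on $R$.

For any $R$, Lemma 2.1 with $\sigma=0$ now colours part of $F\cup F_0$, using all of $P(R)$ and otherwise only $P'$. We colour the rest of $F\cup F_0$ greedily in $P'$. This is possible because at most $d_{F\cup F_0}(u)-b(u)=(1+o(1))\rho^4Q$ positions of $P'$ are ever used at $u$, while each entry has at least $\rho^3Q/2$ colours to choose from. Afterwards exactly
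$$h^*(u)=|P'(u)|+b(u)-d_{F\cup F_0}(u)$$
positions of $P'$ are unused at $u$. This number does not depend on $R$, and $|P'(u)|/2\le h^*(u)\le|P'(u)|$.

*Step 4: the second layer of templates.* For each $u\in U$, take a template with parameter $h^*(u)$, $Z=P'(u)$ and $Y=P''(u)$. Give each vertex $x$ of its class $X$ an entry $e_x^*\notin E'$ through $u$, whose other two vertices are **private** to $x$. This means that they lie outside $U\cup V_0$, are used for no other $x$, and lie outside $S_\alpha$ for the at most three colours $\alpha$ adjacent to $x$. Only $O(m\rho Q)=O(nQ^{-\beta/2})$ private vertices are needed, so a greedy choice works.

Reserve the positions of each private vertex in the colours adjacent to its $x$. Whichever $h^*(u)$ positions of $P'$ remain at $u$ after Step 3, the template lets us colour all the entries $e_x^*$ properly.

*Step 5: counting.* Let $E^*$ consist of the special entries, $F$, $F_0$ and the entries $e_x^*$. Let $P^*$ consist of $U\times K$, the owner positions, the reserved private positions, and some padding positions that make every $P^*_\alpha$ balanced. Any imbalance comes from private positions or from owner positions in $U$. So $O(m\rho Q+mD)=O(nQ^{-\beta/2})$ padding positions suffice. We place them outside $S$, at distinct non-private vertices outside $U\cup V_0$.

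At a private vertex, let $\omega$ be one less than its number of reserved private positions, so that $\omega\le2$. Let $\omega=1$ at a padding vertex, and $\omega=0$ elsewhere. Then (A1) holds, and Steps 2–4 prove (A3).

It remains to check (A2). Each vertex $v$ has $300h(v)+d_G(v)$ owner positions and owns $301h(v)$ special entries, a difference of $j$. This gives (A2) outside $U$. At $u\in U$, the number of positions other than its owner positions is
$$\mathrm{in}(u)+b(u)+|P'(u)|+|P''(u)|=\mathrm{in}(u)+d_{F\cup F_0}(u)+\big(|P''(u)|+h^*(u)\big).$$
The right-hand side is exactly the number of entries of $E^*$ through $u$ other than its own special entries. So (A2) holds at $u$ as well. ∎

## 7 Concluding remarks

### 7.1 Odd orders

What remains of Conjecture 1.1 for large $n$ is to save one colour when $n$ is odd. Our argument never uses the parity of $n$. A merger turns two triples of holes into one, and the cyclic groups of even order show that no such argument can turn one into none. Removing the last triple in even a single colour class would prove Ryser's conjecture for large $n$.

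### 7.2 Steiner triple systems

Meszka, Nedela and Rosa [20] conjectured that a Steiner triple system of order $v>7$ has chromatic index at most $(v+3)/2$. Chains and mergers use only that two vertices determine a third, so they may be useful here. The accounting of holes would have to be different.

### 7.3 Cycle type

A Latin square can be viewed as a properly coloured complete digraph with loops, in which partial transversals are rainbow unions of paths and cycles. In the spirit of [16], one can ask whether its edges can be partitioned into $n+O(1)$ such subgraphs, each consisting of cycles of a given length $k\ge3$ apart from $O(1)$ edges.
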